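\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\B}{\mathbb B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cD}{\mathcal D}

\begin{document}

\title{On self-similar blowup for the defocusing cubic wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in all sufficiently high dimensions the defocusing cubic wave equation has non-trivial, real-valued, exactly self-similar solutions which are analytic across the backward light cone. The profiles are non-radial, as they must be, and can be made arbitrarily small. Their existence was left open by Cadiot, Ionescu and Palasek, and it shows that Tao's non-existence theorem for self-similar solutions does not extend to all dimensions. Iterated Clifford maps and a large dimension limit lead to a model equation in three variables, which we solve by a Lyapunov--Schmidt reduction. The proof does not use a computer.
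\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the defocusing cubic wave equation
\begin{equation}\label{NLW}
(\partial_t^2-\Delta_x)u(t,x)+u(t,x)^3=0
\end{equation}
for a real-valued function $u$ in $d$ space dimensions. The conserved energy is coercive, but for $d\ge5$ it is supercritical with respect to the scaling $u\mapsto\lambda u(\lambda t,\lambda x)$. The simplest candidates for singularities are then the \emph{self-similar} solutions
\begin{equation}\label{SS}
u(t,x)=\frac1{T-t}\,U\Big(\frac{x}{T-t}\Big).
\end{equation}
With $D:=\xi\cdot\nabla$, the function \eqref{SS} solves Eq.~\eqref{NLW} if and only if
\begin{equation}\label{Profile}
(D+1)(D+2)U-\Delta U+U^3=0.
\end{equation}
This equation is elliptic in the unit ball and degenerates on the unit sphere, which corresponds to the backward light cone of $(T,0)$. A solution describes breakdown from smooth data only if it is smooth up to that sphere.

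For the defocusing sign no such solution has been known, and the available evidence pointed to non-existence. Tao \cite[Proposition~2.2]{Tao} excluded smooth, nowhere vanishing self-similar solutions for all defocusing wave systems with a nonlinearity of degree $p$, provided that $d\geq3$ and
\begin{equation}\label{TaoCond}
\frac{d-3}{2}<\frac{2}{p-1}.
\end{equation}
He asked whether this condition is necessary. Cadiot, Ionescu and Palasek \cite[Remark~2.3]{CIP} observed that the maximum principle rules out smooth solutions $U\not\equiv0$ of Eq.~\eqref{Profile} for $d\le5$. They found none numerically in the higher dimensional cases that they studied, and wrote that real smooth profiles ``do not seem to exist''. This led them to construct discretely self-similar solutions instead. We show here that smooth solutions of Eq.~\eqref{Profile} do exist.

\subsection{Main results}

\subsubsection{Preliminaries}
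An elementary observation explains why a radial search cannot succeed.

\begin{proposition}\label{Prop:radial}
Let $d\geq1$. A radial solution of Eq.~\eqref{Profile} that is real analytic near the closed unit ball vanishes identically.
\end{proposition}

\begin{proof}
Write $U(\xi)=g(|\xi|^2)$ with $g$ analytic on $[0,1]$. The Taylor coefficients of $g$ at zero satisfy
\[
2(j+1)(2j+d)g_{j+1}=(2j+1)(2j+2)g_j+(g^3)_j .
\]
If $g_0=0$, then $g=0$. Otherwise we may assume $g_0>0$. Then all $g_j$ are positive and $g_{j+1}/g_j\ge(2j+1)/(2j+d)$, so the radius of convergence is at most one. By Pringsheim's theorem $g$ has a singular point in $(0,1]$, which is a contradiction.
\end{proof}

\subsubsection{Existence of self-similar profiles}
Without symmetry the situation is different.

\begin{theorem}\label{main}
Let $R>1$ and $\varepsilon>0$. There is $d_*\in\N$ such that for every $d\ge d_*$, Eq.~\eqref{Profile} has a real analytic solution $U:\B^d_R\to\R$ with
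\[
0<\sup_{\B^d_R}|U|\le\varepsilon .
\]
In particular, \eqref{SS} is a real analytic solution of Eq.~\eqref{NLW} on $\{|x|<R(T-t)\}$ which blows up at $(T,0)$.
\end{theorem}

\begin{remark}
\textit{The Cauchy problem.} Cut off the data of \eqref{SS} at $t=0$ outside the ball of radius $T>0$. By finite speed of propagation, the resulting smooth solution agrees with \eqref{SS} in the backward light cone as long as it exists, so its lifespan is at most $T$. We do not exclude an earlier singularity outside the cone. Breakdown as such is known for $d\ge9$ by \cite{CIP}. What Theorem~\ref{main} adds is a singularity that is stationary in similarity variables.
\end{remark}

\begin{remark}
\textit{Other dimensions and powers.} Our $d_*$ is an iterated exponential, and we do not estimate it. The smallest dimension in which a smooth profile exists remains unknown. The proof rests on a sign computation which we carry out only for the cubic nonlinearity.
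\end{remark}

\subsubsection{Nowhere vanishing solutions for systems}
Our profiles have zeros, whereas Tao's question concerns solutions without zeros. Such solutions can be built from Theorem~\ref{main}.

\begin{corollary}\label{Cor}
For every sufficiently large $d$ there is $m\in\N$ such that the defocusing system $(\partial_t^2-\Delta_x)u+\nabla F(u)=0$ with $F(y)=\frac14\sum_{j=1}^m y_j^4$ has a smooth solution
\[
u:\{(t,x):t>0,\ |x|\le t\}\to\R^m\setminus\{0\}
\]
that is homogeneous of degree $-1$.
\end{corollary}

Thus \cite[Proposition~2.2]{Tao} becomes false if \eqref{TaoCond} is dropped. We make no claim that the threshold in \eqref{TaoCond} is sharp.

\subsection{Related results}
For defocusing wave equations at the energy critical exponent, global regularity goes back to \cite{Gri,ShaStr}. In the supercritical range, a bound on the critical Sobolev norm implies scattering in many cases, see \cite{KenMer,KilVis,Bul}. Self-similar solutions that are singular on the light cone were used in \cite{KriSch} to construct large global solutions.

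Blowup from smooth data was first obtained by Tao \cite{Tao}, for systems with a specially designed potential. The implosion mechanism found in \cite{MRRS} for the Schr\"odinger equation then gave complex-valued blowup solutions of the wave equation \cite{SWZ1,BucChe}. There are two recent results for real scalar equations. The computer-assisted proof in \cite{CIP} covers $p=3$, $d\ge9$, as well as $p=5$, $d\ge7$ and $p=7$, $d\ge6$. Shao, Wei and Zhang \cite{SWZ2} treat $d\ge4$ and large odd $p$. None of these blowup solutions is of the form \eqref{SS}. By contrast, focusing equations have many smooth radial profiles \cite{BMW,DaiDuy,GloSch}, and self-similar wave maps into negatively curved targets exist in high dimensions \cite{CST}.

Several of our tools come from elsewhere. The quadratic maps in Sec.~\ref{Sec:Clifford} are the harmonic morphisms associated with Clifford systems \cite{FKM,OuWoo}. Related reductions have been applied to elliptic problems in \cite{HenPet,CFP}. That the radial Laplacian turns into a first order operator as $d\to\infty$ is well known from Perelman's work \cite[Sec.~6]{Per} and from large dimension gravity \cite{EmpHer,EEG}. As in \cite{CIP}, we encode regularity at the light cone by an $\ell^1$ algebra of analytic functions, on which the linear operator is triangular. The almost singular direction in Sec.~\ref{Sec:Lin} is a wave packet pseudomode in the sense of \cite{TreCha}. All that we need from these techniques is proved below.

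\subsection{Notation}
We write $\B^d_R$ for the open ball of radius $R$ about the origin of $\R^d$, and $(x)_k=x(x+1)\cdots(x+k-1)$. A sequence $f=(f_i)_{i\ge0}$ is identified with the power series $\sum f_is^i$. The norm $\|\cdot\|$ of a power series is the sum of the absolute values of its coefficients, so that $\|fg\|\le\|f\|\|g\|$. Non-integer indices are rounded down. The constants in $\lesssim$, $\simeq$ and $O(\cdot)$ are absolute, and $o(1)$ refers to the limit $n\to\infty$ of the parameter $n$ introduced next.

\section{The profile equation in Clifford variables}\label{Sec:Clifford}

Fix an integer $K\geq2$ and put
\begin{equation}\label{Param}
\ell:=2^K,\qquad n:=2\ell,\qquad X:=\frac{72}{5}\,n,\qquad b:=\frac1{576}.
\end{equation}
We use variables $s\in\R$, $w=(w_1,\dots,w_{K-1})\in\R^{K-1}$ and $\eta=(\eta_1,\eta_2)\in\R^2$, to which we assign the degrees
\begin{equation}\label{Deg}
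\deg s=2,\qquad \deg w_j=2^{j+1},\qquad\deg\eta_1=\deg\eta_2=\ell .
\end{equation}

\subsection{Reduction of the Laplacian}

\begin{lemma}\label{Le:Clifford}
There are a polynomial $v(s,w)$ with $v(s,0)=s^{\ell-1}$, and differential operators $S_0,\dots,S_{K-1}$ in $(s,w,\eta)$ of order at most two, with the following properties. The $S_j$ have polynomial coefficients and commute with sign changes of $\eta_1$ and $\eta_2$. For every $N\ge2$ there are integers $d=d_0\ge\dots\ge d_{K-1}\ge N$ and a polynomial map $\Phi_N=(s,w,\eta):\R^d\to\R^{K+2}$ such that:
\begin{enumerate}
\item The components of $\Phi_N$ are homogeneous of the degrees \eqref{Deg}, and $\eta_1\eta_2\not\equiv0$.
\item For every $R>0$, $\sup_{|\xi|\le R}|\Phi_N(\xi)|\to0$ as $N\to\infty$.
\item For smooth $V$,
\[
\Delta(V\circ\Phi_N)=\Big[X\big(\partial_s+b\ell\, v\,\Delta_\eta\big)V+\sum_{j=0}^{K-1}d_j^{-1}S_jV\Big]\circ\Phi_N .
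\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$ and $Z'=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Given $m\in\N$, the matrices
\[
P_i=Z^{\otimes(i-1)}\otimes Z'\otimes 1^{\otimes(m-i)},\qquad i=1,\dots,m,
\]
are symmetric and traceless, and $P_iP_j+P_jP_i=2\delta_{ij}$. Define $q:\R^{2^m}\to\R^m$ by $q_i(x)=\langle P_ix,x\rangle$. Then $\Delta q_i=0$ and $\nabla q_i\cdot\nabla q_j=4|x|^2\delta_{ij}$. For a unit vector $e\in\R^m$, the matrix $\sum e_iP_i$ is a traceless symmetric involution. Hence $|q(x)|\le|x|^2$, and a unit eigenvector with eigenvalue $1$ is mapped to $e$. In particular, $q$ is onto. On functions of $\rho=|x|^2$ and $y=q(x)$, the chain rule gives
\begin{equation}\label{Chain}
\Delta_x=\big(2\cdot2^m+4\rho\partial_\rho+8\,y\cdot\nabla_y\big)\partial_\rho+4\rho\Delta_y .
\end{equation}

Set $d_K=N$ and $d_j=2^{d_{j+1}}$ for $j<K$. For $x^{(0)}=\xi\in\R^{d_0}$, let $x^{(j+1)}=q(x^{(j)})\in\R^{d_{j+1}}$. Put
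\[
\sigma_j=|x^{(j)}|^2/c_j\quad(0\le j<K),\qquad \eta=\big(x^{(K)}_1,x^{(K)}_2\big)/c_K,
\]
where
\[
c_j=\frac{2^{j+1}d_j\,c_0\cdots c_{j-1}}{X}\quad(0\le j<K),\qquad c_K^2=\frac{4^Kc_0\cdots c_{K-1}}{Xb\ell}.
\]
Applying \eqref{Chain} $K$ times, we find that on functions of $(\sigma,\eta)$
\[
\Delta=X\sum_{j<K}2^j\sigma_0\cdots\sigma_{j-1}\Big(1+\frac{2\sigma_j\partial_{\sigma_j}+4E_{j+1}}{d_j}\Big)\partial_{\sigma_j}+Xb\ell\,\sigma_0\cdots\sigma_{K-1}\Delta_\eta .
\]
Here $E_j=\sum_{j\le i<K}2^{i-j+1}\sigma_i\partial_{\sigma_i}+2^{K-j}\eta\cdot\nabla_\eta$ is the Euler operator of $\R^{d_j}$.

Now we change variables by $\sigma_j=p_j(s,w)$, where
\[
p_0=s,\qquad p_j(s,w)=w_j+2^j\int_0^s(p_0\cdots p_{j-1})(s',w)\,ds' .
\]
This map is triangular, so it has a polynomial inverse. It respects the degrees and does not depend on $N$. By construction $\partial_s=\sum_j2^j\sigma_0\cdots\sigma_{j-1}\partial_{\sigma_j}$, and $p_j(s,0)=s^{2^j}$ by induction. This gives (3) with $v=p_0\cdots p_{K-1}$. Property (1) holds because each $q$ is quadratic and onto. Property (2) holds because $|x^{(j)}|\le|\xi|^{2^j}$ and all $c_j$ tend to infinity with $N$.
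\end{proof}

\subsection{The model equation}
By (1), the operator $D$ acts on $V\circ\Phi_N$ by multiplying each monomial of $V$ by its degree. We use the same letter for this operator on power series. If we drop the $S_j$ and replace $v$ by $s^{\ell-1}$, the linear part of Eq.~\eqref{Profile} acts on $w^\beta V(s,\eta)$ through
\[
\cL_k:=M_k-X\big(\partial_s+b\ell s^{\ell-1}\Delta_\eta\big),\qquad M_k:=(D+k+1)(D+k+2),
\]
where $k=\deg w^\beta\in4\N_0$.

Let $\cX$ be the Banach space of real power series in $(s,\eta)$ that have finite norm and are odd in $\eta_1$ and in $\eta_2$. It is closed under products of three elements. Let $\cD=\{V\in\cX:D^2V\in\cX\}$. The monomial of lowest degree in $\cX$ is
\[
Y:=\eta_1\eta_2,\qquad \deg Y=n .
\]
Theorem~\ref{main} will follow by perturbation from the next result.

\begin{proposition}\label{Prop:model}
For all sufficiently large $K$ there is $V_0\in\cD$ with $\cL_0V_0+V_0^3=0$ such that
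\begin{enumerate}
\item the coefficient of $Y$ in $V_0$ is not zero;
\item $\cL_k+3V_0^2:\cD\to\cX$ is invertible for every $k\in\N_0\setminus\{1\}$.
\end{enumerate}
\end{proposition}

The value $k=1$ has to be excluded, since it corresponds to time translation.

The proof has three parts. In Sec.~\ref{Sec:Lin} we show that $\cL_0^{-1}$ is an exponentially large operator of rank one plus a small remainder. The model equation therefore reduces to a scalar equation for an amplitude $a$, which is approximately
\[
1+Aa^2-3Ba^4=0 .
\]
The defocusing sign makes $A$ positive. In Sec.~\ref{Sec:Coeff} we show that $B$ is positive too, and exponentially larger than $A$. Its sign comes from nearly resonant modes of degree four in $\eta$. In Sec.~\ref{Sec:Nonl} we solve the scalar equation, prove Proposition~\ref{Prop:model}, and deduce the main results. From now on $n$ is assumed to be large.

\section{The linear model operator}\label{Sec:Lin}

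\subsection{Inversion}
A monomial $s^i\eta^\gamma\in\cX$ has degree $\nu=2i+|\gamma|\ell$, and $\nu^2\ge4|\gamma|ni$. By \eqref{Param},
\begin{equation}\label{Mono}
\|X\partial_s(s^i\eta^\gamma)\|\le\frac{18}{5|\gamma|}\,\nu^2,\qquad
\|Xb\ell s^{\ell-1}\Delta_\eta(s^i\eta^\gamma)\|\le\frac{\nu^2}{20}.
\end{equation}
Thus $\cL_k:\cD\to\cX$ is bounded. Moreover $\cL_k(fY)=(\cT_kf)Y$ for $f=f(s)$, where
\[
(\cT_kf)_i=\mu^k_if_i-X(i+1)f_{i+1},\qquad\mu_i^k=(2i+n+k+1)(2i+n+k+2).
\]
The formal kernel of $\cT_k$ is spanned by
\begin{equation}\label{phi}
\phi^k_i=\mathrm{const}\cdot\frac{(2i+n+k)!}{X^i\,i!},\qquad
\theta_i^k:=\frac{\phi^k_{i+1}}{\phi^k_i}=\frac{\mu_i^k}{X(i+1)} .
\end{equation}
The ratio $\theta^k_i$ is increasing in $k$, convex in $i$, and tends to infinity with $i$. Hence $\phi^k\notin\ell^1$, and for $f\in\ell^1$ the only summable solution of $\cT_kg=f$ is
\begin{equation}\label{Tinv}
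g_i=(\cT_k^{-1}f)_i=\phi_i^k\sum_{j\ge i}\frac{f_j}{\mu_j^k\phi_j^k}.
\end{equation}
It satisfies $\sum_i\mu_i^k|g_i|<\infty$, because $\sum_{i\le j}\mu_i^k\phi_i^k/(\mu_j^k\phi_j^k)$ is bounded in $j$.

Let $\Pi$ be the projection onto the monomials with $|\gamma|\ge4$.

\begin{lemma}\label{Le:inv}
For every $k\in\N_0$, the operator $\cL_k:\cD\to\cX$ is invertible, and
\[
\cL_k^{-1}F=G_kF+(\cT_k^{-1}J_kF)Y ,
\]
where $G_k:\cX\to\Pi\cX$ and $J_k:\cX\to\ell^1$ satisfy $\|G_k\|\le5n^{-2}$ and $\|J_k\|\le1$. If $F=\Pi F$, then $J_kF$ is divisible by $s^{\ell-1}$.
\end{lemma}

\begin{proof}
By \eqref{Mono}, the operator $\Pi(M_k-\cL_k)M_k^{-1}$ has norm at most $\frac9{10}+\frac1{20}$ on $\Pi\cX$. So $\Pi\cL_k$ is invertible there. Let $G_k$ be its inverse composed with $\Pi$. Then $\|M_kG_kF\|\le20\|\Pi F\|$, and $\|G_k\|\le5n^{-2}$ since $\nu\ge2n$ on $\Pi\cX$. Define $J_k$ by
\[
(J_kF)Y=(1-\Pi)\big[F+Xb\ell s^{\ell-1}\Delta_\eta G_kF\big].
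\]
By \eqref{Mono}, $\|J_kF\|\le\|(1-\Pi)F\|+\|\Pi F\|=\|F\|$. Finally, $\cL_k(fY+V)=F$ with $V=\Pi V$ is equivalent to $V=G_kF$ and $\cT_kf=J_kF$.
\end{proof}

\subsection{The almost singular direction}
Put $k_1=\lfloor3n/5\rfloor$. For $k=\kappa n\le k_1$ and $i=tn$ with $\frac1{20}\le t\le3$ we have
\begin{equation}\label{theta}
\log\theta_i^k=-\Psi_\kappa'(t)+O(1/n),\qquad\Psi'_\kappa(t)=\log\frac{72t}{5(2t+1+\kappa)^2},
\end{equation}
where we choose the primitive
\[
\Psi_\kappa(t)=t\log\frac{72t}{5(2t+1+\kappa)^2}-(1+\kappa)\log(2t+1+\kappa)+t .
\]
The function $\Psi_\kappa'$ has two simple zeros $t_-(\kappa)<t_+(\kappa)$ and is positive between them. As $\kappa$ increases from $0$ to $\frac35$, the pair $(t_-,t_+)$ moves monotonically from $(\frac1{10},\frac52)$ to $(\frac25,\frac85)$.

By convexity, $\theta_i^k\le1$ holds exactly for $i_k^-\le i<i_k^+$, with integers $i_k^\pm=nt_\pm(\kappa)+O(1)$. So $\phi^k_i$ increases up to $i_k^-$, is non-increasing up to $i_k^+$, and increases afterwards. Note that
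\begin{equation}\label{turn}
i_k^-<\ell-1,\qquad \tfrac32n<i_k^+\le i_0^+<3n-1 .
\end{equation}
We normalize $\phi^k$ by $\phi^k_{i_k^-}=1$ and set
\[
Q_k:=1/\phi^k_{i_k^+}=\max_{i\le j}\phi_i^k/\phi_j^k .
\]
Summing \eqref{theta} gives
\begin{equation}\label{phias}
\phi_i^k\simeq\exp\big(-n[\Psi_\kappa(i/n)-\Psi_\kappa(t_-(\kappa))]\big),\qquad n/20\le i\le3n .
\end{equation}
For $k\le k_1$ we define
\begin{gather*}
\omega_k:=\sum_{i\le i_k^+}\phi_i^ks^i,\qquad
\lambda_k(f):=\sum_{j\ge i_k^-}\frac{f_j}{\mu_j^k\phi_j^k},\qquad
r_kf:=\cT_k^{-1}f-\lambda_k(f)\,\omega_k,\\
W_k:=\omega_kY,\qquad\Lambda_k(F):=\lambda_k(J_kF),\qquad\cR_kF:=G_kF+(r_kJ_kF)Y .
\end{gather*}
Then $\Lambda_k(F)$ is the coefficient of $s^{i_k^-}Y$ in $\cL_k^{-1}F$, and
\begin{equation}\label{split}
\cL_k^{-1}F=\Lambda_k(F)W_k+\cR_kF .
\end{equation}

\begin{proposition}\label{Prop:lin}
For $0\le k\le k_1$,
\[
\|W_k\|\le3n,\qquad\|\Lambda_k\|\le n^{-2}Q_k,\qquad\|\cR_k\|\le4/n,\qquad Q_k\lesssim e^{-1.16k}Q_0 .
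\]
Furthermore, $Q_0\simeq e^{(12/5-\log5)n}$, where $\frac{12}5-\log5>0.7905$. For $k>k_1$ we have $\|\cL_k^{-1}\|\lesssim e^{n/10}$ on $\cX$.
\end{proposition}

\begin{proof}
The first two bounds follow from $\phi^k_i\le1$ for $i\le i_k^+$ and $\phi^k_j\ge1/Q_k$ for $j\ge i_k^-$. By \eqref{Tinv}, the non-zero matrix entries of $r_k$ are
\begin{equation}\label{rk}
(r_k)_{ij}=\frac{\phi_i^k}{\mu_j^k\phi_j^k}\cdot
\begin{cases}
+1,& i\le j<i_k^-\ \text{ or }\ i_k^+<i\le j,\\
-1,& i_k^-\le j<i\le i_k^+ .
\end{cases}
\end{equation}
In each case $\phi_i^k\le\phi_j^k$. The $j$th column therefore has norm at most $(j+3n)/(2j+n)^2\le3/n$. With Lemma~\ref{Le:inv} this gives the bound on $\cR_k$.

By \eqref{phias}, $Q_k\simeq e^{nI(k/n)}$ with
\[
I(\kappa)=\int_0^\infty\max\{0,\Psi_\kappa'(t)\}\,dt=\Psi_\kappa(t_+)-\Psi_\kappa(t_-).
\]
The integrand is convex in $\kappa$, and hence so is $I$. We have
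\[
I(0)=\tfrac{12}5-\log5=0.7905\ldots,\qquad I(\tfrac35)=\tfrac65-\tfrac85\log2=0.0909\ldots
\]
Therefore $I(\kappa)\le I(0)-1.16\kappa$ on $[0,\frac35]$.

For $k>k_1$, monotonicity of $\theta^k_i$ in $k$ gives $\phi_i^k/\phi_j^k\le Q_{k_1}\lesssim e^{n/10}$ whenever $i\le j$. Since $(j+1)/\mu_j^k\le1$, the last claim follows from \eqref{Tinv} and Lemma~\ref{Le:inv}.
\end{proof}

\section{The interaction coefficients}\label{Sec:Coeff}

We drop the index $k$ when it is zero. For $k\le k_1$ we set
\[
A_k:=\Lambda_k(W^2W_k),\qquad B_k':=\Lambda_k\big(WW_k\,\cR(W^3)\big),\qquad B_k'':=\Lambda_k\big(W^2\,\cR_k(W^2W_k)\big),
\]
and $A:=A_0$, $B:=B_0'=B_0''$.

These numbers are computed in the Hermite basis
\[
H_\gamma:=\exp(-bs^\ell\Delta_\eta)\eta^\gamma=h_{\gamma_1}(\eta_1)h_{\gamma_2}(\eta_2).
\]
With $z:=2bs^\ell$, the polynomials $h_j=h_j(y)$ satisfy
\begin{equation}\label{Herm}
h_1=y,\qquad y^2h_1=h_3+3zh_1,\qquad y^2h_3=h_5+7zh_3+6z^2h_1 .
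\end{equation}
Each $H_\gamma$ is homogeneous of degree $|\gamma|\ell$ and is annihilated by $\partial_s+b\ell s^{\ell-1}\Delta_\eta$. Hence
\[
\cL_k(fH_\gamma)=(\cT_{k+(|\gamma|-2)\ell}f)H_\gamma .
\]
If $|\gamma|\ge4$, then $(1-\Pi)H_\gamma$ is divisible by $s^\ell$, and $\ell>i_k^-$. Consequently,
\begin{equation}\label{high}
\Lambda_k(fH_\gamma)=0,\qquad\cR_k(fH_\gamma)=(\cT^{-1}_{k+(|\gamma|-2)\ell}f)H_\gamma\qquad(|\gamma|\ge4).
\end{equation}
On the other hand, $\Lambda_k(fY)=\lambda_k(f)$ and $\cR_k(fY)=(r_kf)Y$.

\begin{lemma}\label{Le:A}
We have $0<A\le e^{0.62n}$, and $A_k\ge3^{-k}(A-e^{0.15n})$ for $0\le k\le k_1$.
\end{lemma}

\begin{proof}
By \eqref{Herm}, the coefficient of $H_{11}=Y$ in the Hermite expansion of $Y^3$ is $9z^2=36b^2s^n$. So by \eqref{high},
\begin{equation}\label{Ak}
A_k=36b^2\sum_{i_1,i_2\le i^+,\ i_3\le i_k^+}\frac{\phi_{i_1}\phi_{i_2}\phi^k_{i_3}}{\mu_j^k\phi_j^k},\qquad j=n+i_1+i_2+i_3 .
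\end{equation}
All terms are positive, and there are $O(n^3)$ of them.

Let $k=0$, and let $A^\flat$ be the part of the sum with $i_1,i_2,i_3\le\frac32n$. By \eqref{phias}, every other term is at most $\phi_{3n/2}Q\simeq e^{n[\Psi(5/2)-\Psi(3/2)]}$. Here
\[
\Psi(\tfrac52)-\Psi(\tfrac32)=1-\log\tfrac32-\tfrac32\log\tfrac{27}{20}=0.144\ldots
\]
Thus $A-A^\flat\le e^{0.15n}$.

To bound $A^\flat$, put $\tilde\phi_i=(\frac{27}{20})^i\phi_i$. The equation $\Psi'(t)=\log\frac{27}{20}$ has the roots $\frac16$ and $\frac32$. Hence $\tilde\phi_i$ increases up to $\frac n6+O(1)$, decreases up to $\frac32n+O(1)$, and then increases again. For the terms of $A^\flat$ this gives
\[
\frac{\phi_{i_1}\phi_{i_2}\phi_{i_3}}{\phi_j}
=\Big(\frac{27}{20}\Big)^n\,\frac{\tilde\phi_{i_1}\tilde\phi_{i_2}\tilde\phi_{i_3}}{\tilde\phi_j}
\lesssim\frac{\phi_{n/6}^3}{\phi_{3n/2}}
\simeq e^{n[\Psi(3/2)-3\Psi(1/6)+2\Psi(1/10)]}.
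\]
The bracket equals $\frac65+\log\frac59=0.612\ldots$, which proves the first claim.

Now let $k\le k_1$. By \eqref{turn} we may bound \eqref{Ak} from below by the terms with $i_1,i_2,i_3\le\frac32n$. Put $x_m=2i_m+n+1$ and $\Sigma=x_1+x_2+x_3=2j+n+3$. By \eqref{phi}, each term is the corresponding term of $A^\flat$ multiplied by $(x_3)_k/(\Sigma)_k$. The terms of $A^\flat$ are symmetric in $i_1,i_2,i_3$, and $x\mapsto(x)_k$ is convex for $x>0$. Since
\[
\tfrac13\big[(x_1)_k+(x_2)_k+(x_3)_k\big]\ge(\Sigma/3)_k\ge3^{-k}(\Sigma)_k ,
\]
we obtain $A_k\ge3^{-k}A^\flat$.
\end{proof}

The next lemma contains the sign on which the construction rests. It also explains the choice of $X$, which makes its bounds match those of Proposition~\ref{Prop:lin} up to powers of $n$. We prove it in Appendix~\ref{App}.

\begin{lemma}\label{Le:B}
There is $c_*>0$ such that, uniformly for $0\le k\le\log^2n$,
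\[
B_k'=(c_*+o(1))n^{-3/2}Q_k,\qquad B_k''=(c_*+o(1))n^{-3/2}Q_k,\qquad Q_k=(1+o(1))5^{-k}Q .
\]
In particular, $B\simeq n^{-3/2}Q$ and $B\ge e^{0.79n}$.
\end{lemma}

\section{Nonlinear theory}\label{Sec:Nonl}

\subsection{Proof of Proposition \ref{Prop:model}: existence}
By \eqref{split}, an element $V\in\cX$ lies in $\cD$ and solves $\cL_0V+V^3=0$ if for some $a\in\R$
\begin{equation}\label{LS}
V=aW-\cR(V^3),\qquad a+\Lambda(V^3)=0 .
\end{equation}
Let $0<a\le n^{-4}$. By Proposition~\ref{Prop:lin}, the map $V\mapsto aW-\cR(V^3)$ is a contraction on the ball $\|V\|\le6na$. Its fixed point $V^a$ depends continuously on $a$, and in norm
\begin{equation}\label{Va}
V^a=aW-a^3\cR(W^3)+O(n^5a^5).
\end{equation}
Therefore $(V^a)^3=a^3W^3-3a^5W^2\cR(W^3)+O(n^7a^7)$. The second equation in \eqref{LS} becomes $\chi(a)=0$, where
\[
\chi(a):=1+a^{-1}\Lambda\big((V^a)^3\big)=1+Aa^2-3Ba^4+O(n^5a^6Q).
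\]
By Lemma~\ref{Le:B}, the error is $O(n^{-1}Ba^4)$. Now $\chi(a)\to1$ as $a\to0$, while $\chi(n^{-4})<0$ by Lemmas~\ref{Le:A} and~\ref{Le:B}. So $\chi$ has a zero $a\in(0,n^{-4})$. We fix one and put $V_0:=V^a$.

With $\Theta:=1+Aa^2$ we have
\begin{equation}\label{bal}
3Ba^4=(1+o(1))\Theta,\qquad a^2\lesssim B^{-1/2}+A/B\lesssim e^{-0.17n}.
\end{equation}
Since $V_0^3=\Pi V_0^3$, the series $J_0(V_0^3)$ is divisible by $s^{\ell-1}$. By \eqref{turn} and \eqref{rk}, the coefficient of $Y$ in $\cR(V_0^3)$ then vanishes. The coefficient of $Y$ in $V_0$ is thus $a\phi_0\ne0$, which proves part (1).

\subsection{Proof of Proposition \ref{Prop:model}: non-degeneracy}
It suffices to invert $1+3\cL_k^{-1}V_0^2$ on $\cX$. For $k>k_1$, Proposition~\ref{Prop:lin} and \eqref{bal} give
\[
\|3\cL_k^{-1}V_0^2\|\lesssim e^{n/10}n^2a^2=o(1),
\]
and a Neumann series applies.

Let $k\le k_1$. By \eqref{split}, our operator is a rank one perturbation of the invertible operator $1+3\cR_kV_0^2$. It is invertible if
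\[
\delta_k:=1+3\Lambda_k\big(V_0^2\,(1+3\cR_kV_0^2)^{-1}W_k\big)\ne0 .
\]
Inserting \eqref{Va} and the Neumann series, we get
\begin{equation}\label{delta}
\delta_k=1+3a^2A_k-6a^4B_k'-9a^4B_k''+O(n^5a^6Q_k).
\end{equation}
Since $a^2e^{0.15n}=o(1)$, Lemma~\ref{Le:A} shows that
\begin{equation}\label{pos}
1+3a^2A_k\ge(1-o(1))\,3^{1-k}\Theta\qquad(1\le k\le k_1).
\end{equation}

If $k\le\log^2n$, then by Lemma~\ref{Le:B} and \eqref{bal},
\[
\delta_k=1+3a^2A_k-(1+o(1))\,5^{1-k}\Theta .
\]
For $k=0$ this is at most $(-2+o(1))\Theta<0$. For $k\ge2$ it is positive by \eqref{pos}.

If $\log^2n<k\le k_1$, we use Proposition~\ref{Prop:lin} instead. The last three terms in \eqref{delta} are then
\[
O(n^2a^4Q_k)=O(n^4e^{-1.16k}\Theta)=o(3^{-k}\Theta),
\]
because $\log3<1.1$. So $\delta_k>0$ by \eqref{pos}. This proves part (2). \qed

\subsection{Proof of Theorem \ref{main}}
Fix $K$ and $V_0$ as in Proposition~\ref{Prop:model}. In this subsection constants may depend on them. By \eqref{Mono} and the inequality $i/(2i+k)^2\le1/(8k)$,
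\[
\|(\cL_k+3V_0^2-M_k)M_k^{-1}\|\le\frac X{8k}+\frac1{20}+\frac{3\|V_0\|^2}{k^2}\le\frac12
\]
for large $k$. Together with Proposition~\ref{Prop:model}, this shows that
\[
C_0:=\sup_{k\in4\N_0}\|M_k(\cL_k+3V_0^2)^{-1}\|<\infty .
\]

For $0<\tau\le1$, let $\cX_\tau$ and $\cD_\tau$ be the spaces of series $V=\sum_\beta w^\beta V_{[\beta]}$ with $V_{[\beta]}\in\cX$ for which, respectively,
\[
\|V\|_{\cX_\tau}=\sum_\beta\tau^{|\beta|}\|V_{[\beta]}\|,\qquad
\|V\|_{\cD_\tau}=\sum_\beta\tau^{|\beta|}\|M_{k(\beta)}V_{[\beta]}\|
\]
is finite. Here $k(\beta)=\deg w^\beta\in4\N_0$. Put $\cL_*V=\sum_\beta w^\beta\cL_{k(\beta)}V_{[\beta]}$. Since $V_0$ does not depend on $w$, we have $\cL_*V_0+V_0^3=0$. Also, $\cL_*+3V_0^2:\cD_\tau\to\cX_\tau$ has an inverse of norm at most $C_0$, for every $\tau$.

By Lemma~\ref{Le:Clifford}, the function $U=V\circ\Phi_N$ solves Eq.~\eqref{Profile} wherever $\Phi_N$ takes values in the open polydisc
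\begin{equation}\label{poly}
|s|<1,\qquad|w_j|<\tau,\qquad|\eta_1|,|\eta_2|<1,
\end{equation}
provided that $V\in\cD_\tau$ satisfies
\[
\cL_*V+V^3=\mathcal PV,\qquad\mathcal P:=Xb\ell\,(v-s^{\ell-1})\Delta_\eta+\sum_jd_j^{-1}S_j .
\]
Every monomial of $v-s^{\ell-1}$ contains a factor $w_j$. The operators $S_j$ preserve the parities in $\eta$, have order at most two and have polynomial coefficients. Hence
\[
\|\mathcal P\|_{\cD_\tau\to\cX_\tau}\le C\tau+C_\tau/N ,
\]
where $C$ does not depend on $\tau$ and neither constant depends on $N$.

With $V=V_0+V_1$, the equation reads
\[
V_1=(\cL_*+3V_0^2)^{-1}\big[\mathcal P(V_0+V_1)-3V_0V_1^2-V_1^3\big].
\]
Choose $\varrho>0$ smaller than the modulus of the coefficient of $Y$ in $V_0$, and so small that the last two terms contribute a Lipschitz constant at most $\frac14$ on the ball $\|V_1\|_{\cD_\tau}\le\varrho$. This choice does not depend on $\tau$. Now take $\tau$ small and then $N$ large. The right hand side becomes a contraction of that ball into itself. We obtain a solution $V$ with $\|V\|_{\cX_\tau}\le\|V_0\|+\varrho$ in which $Y$ has a coefficient $c\neq0$.

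For large $N$, the map $\Phi_N$ sends $\B^d_R$ into \eqref{poly}. Hence $U=V\circ\Phi_N$ is a real analytic solution of Eq.~\eqref{Profile} on $\B_R^d$. Every monomial of $V$ is divisible by $Y$, so
\[
|U|\le(\|V_0\|+\varrho)\,|\eta_1\eta_2|\le\varepsilon
\]
on $\B^d_R$ for large $N$. The homogeneous part of $U$ of lowest degree is $c\,\eta_1(\xi)\eta_2(\xi)$, so $U\not\equiv0$.

This proves the theorem in one dimension $d=d_*$. For larger $d$ we regard $U$ as independent of the additional variables. \qed

\subsection{Proof of Corollary \ref{Cor}}
Let $U$ be as in Theorem~\ref{main}. By analyticity it does not vanish identically on the unit ball. Eq.~\eqref{Profile} can be written as
\[
-\sum_{i,j}(\delta_{ij}-\xi_i\xi_j)\partial_i\partial_jU+4\xi\cdot\nabla U+2U+U^3=0 .
\]
This excludes a positive maximum and a negative minimum in the open unit ball. So $U$ does not vanish identically on the unit sphere either.

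The function $u_*(t,x)=t^{-1}U(x/t)$ solves Eq.~\eqref{NLW} on the cone $\{t>0,\ |x|\le t\}$. It is non-zero on some timelike ray and on some null ray from the origin. The orthochronous Lorentz group preserves the equation, the cone and homogeneity, and it acts transitively on the rays of each type. Hence for every ray in the cone there is a Lorentz transformation $L$ such that $u_*\circ L$ is non-zero on that ray and on all nearby rays. The set of rays is compact, so finitely many transformations $L_1,\dots,L_m$ suffice. Then $u=(u_*\circ L_1,\dots,u_*\circ L_m)$ has the required properties. \qed

\appendix
\section{Proof of Lemma \ref{Le:B}}\label{App}

All limits are taken as $n\to\infty$ and are uniform in $0\le k\le\log^2n$. For a family of sequences $f\in\ell^1$, a number $t>0$ and $\varphi\in L^1(\R)$, we write $f\sim(t,\varphi)$ if the step functions
\[
x\mapsto\sqrt n\,f_{\lfloor tn+x\sqrt n\rfloor}
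\]
converge to $\varphi$ in $L^1(\R)$. Here $f_i=0$ for $i<0$, and the $L^1$ norm of the step function equals $\|f\|$. Suppose that $f\sim(t,\varphi)$ and $g\sim(t',\varphi')$. Approximating $\varphi$ and $\varphi'$ by test functions and using Riemann sums, we see that
\begin{equation}\label{conv}
fg\sim(t+t',\varphi*\varphi'),\qquad s^\ell f\sim(t+\tfrac12,\varphi).
\end{equation}

\emph{Step 1: the two turning points.}
By \eqref{theta}, we have $\log\theta_i^k=-\Psi'(i/n)+O(n^{-1}\log^2n)$ for $n/20\le i\le3n$, and $i_k^\pm=nt_\pm(0)+O(\log^2n)$. Moreover $\Psi''(\frac1{10})=\frac{20}3$ and $\Psi''(\frac52)=-\frac4{15}$. Summation gives, locally uniformly in $x$,
\begin{equation}\label{gauss}
\phi^k_{n/10+x\sqrt n}\to\varphi_0(x):=e^{-10x^2/3},\qquad
Q_k\,\phi^k_{5n/2+x\sqrt n}\to e^{2x^2/15}.
\end{equation}
Together with \eqref{phi}, this yields
\[
Q_k=(1+o(1))\frac{\phi^k_{i^-}}{\phi^k_{i^+}}=(1+o(1))\,Q\,\frac{(2i^-+n+1)_k}{(2i^++n+1)_k}=(1+o(1))5^{-k}Q ,
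\]
which is the last asymptotic relation of the lemma.

By convexity in $i$, there is $c>0$ such that $\theta_i^k\ge1+c/\sqrt n$ for $i\le\frac n{10}-\sqrt n$, and $\theta_i^k\le1-c/\sqrt n$ for $\frac n{10}+\sqrt n\le i\le2n$. Also $\theta^k_i\le1$ for $2n\le i<i_k^+$. So, for some $c'>0$,
\begin{equation}\label{tail}
\phi_i^k\lesssim e^{-c'|i-n/10|/\sqrt n}\qquad(0\le i\le i_k^+).
\end{equation}
By dominated convergence, $n^{-1/2}\omega_k\sim(\frac1{10},\varphi_0)$.

Finally, $0<n^2/(Q_k\mu_j^k\phi_j^k)\le1$ for $j\ge i_k^-$. Hence \eqref{gauss} shows that
\begin{equation}\label{pair}
f\sim(\tfrac52,\varphi)\quad\Longrightarrow\quad\frac{n^2}{Q_k}\lambda_k(f)\to\frac1{36}\int_\R\varphi(x)e^{-2x^2/15}\,dx .
\end{equation}

\emph{Step 2: the inverses act by multiplication.}
For $m\in\{0,1,2\}$ let
\[
t_m=\frac{13}{10}-\frac m2,\qquad\alpha_m=(2t_m+1+m)^2-\frac{72}5t_m .
\]
Explicitly,
\[
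\alpha_0=-\frac{144}{25},\qquad\alpha_1=\frac{36}{25},\qquad\alpha_2=\frac{216}{25}.
\]
Put $\mathcal S_0=r_k$, and $\mathcal S_m=\cT_{k+mn}^{-1}$ for $m=1,2$. Let $f\sim(t_m,\varphi)$. If $m=0$, assume in addition that the part of $f$ with indices outside $[n,2n]$ has norm $o(1/n)$. We claim that
\begin{equation}\label{mult}
n^2\mathcal S_mf\sim(t_m,\varphi/\alpha_m).
\end{equation}

For $m=1,2$ we have $Xi\le\frac9{10}(2i+2n)^2\le\frac9{10}\mu_i^{k+mn}$, and hence $\|\mathcal S_m\|\lesssim n^{-2}$. For $m=0$ the same bound holds on sequences supported in $[n,2n]$. This follows from \eqref{rk}, since $\theta_i^k\le0.95$ for $n\le i\le2.2n$ and $\theta_i^k\le1$ from there up to $i_k^+$. The remaining part of $f$ is negligible, because $\|r_k\|\le3/n$.

Take $\tilde\varphi\in C_c^\infty(\R)$ and let $\tilde f_i=n^{-1/2}\tilde\varphi((i-t_mn)/\sqrt n)$. Then $\sum_i|\tilde f_{i+1}-\tilde f_i|\to0$, and therefore
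\[
\|n^{-2}\cT_{k+mn}\tilde f-\alpha_m\tilde f\|\to0 .
\]
Moreover $\mathcal S_m\cT_{k+mn}\tilde f=\tilde f$. For $m=0$ this holds because $\lambda_k(\cT_k\tilde f)=\tilde f_{i_k^-}=0$, and in this case $\cT_k\tilde f$ is supported in $[n,2n]$. Consequently,
\[
\|n^2\mathcal S_mf-\alpha_m^{-1}\tilde f\|=\big\|n^2\mathcal S_m\big(f-\alpha_m^{-1}n^{-2}\cT_{k+mn}\tilde f\big)\big\|\lesssim\|\varphi-\tilde\varphi\|_{L^1}+o(1).
\]
Since $\tilde\varphi$ is arbitrary, \eqref{mult} follows.

\emph{Step 3: the sign.}
Both $B_k'$ and $B_k''$ are of the form
\[
\Lambda_k\big(fY^2\,\cR_{k'}(gY^3)\big),\qquad k'\in\{0,k\},
\]
where $f$ is a product of two and $g$ a product of three factors from $\{\omega_0,\omega_k\}$. By Step 1 and \eqref{conv},
\[
n^{-1}f\sim(\tfrac15,\varphi_0^{*2}),\qquad n^{-3/2}g\sim(\tfrac3{10},\varphi_0^{*3}).
\]
By \eqref{Herm}, $Y^3=H_{33}+3z(H_{31}+H_{13})+9z^2H_{11}$. So by \eqref{high}, with $\mathcal S_m$ formed for $k'$,
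\[
\cR_{k'}(gY^3)=\mathcal S_2(g)H_{33}+3\mathcal S_1(zg)(H_{31}+H_{13})+9\mathcal S_0(z^2g)H_{11}.
\]
Again by \eqref{Herm}, the coefficient of $H_{11}$ is $36z^4$ in $Y^2H_{33}$, it is $18z^3$ in $Y^2H_{31}$ and $Y^2H_{13}$, and it is $9z^2$ in $Y^2H_{11}$. Our quantity therefore equals
\begin{equation}\label{final}
\lambda_k\Big(f\big[36z^4\mathcal S_2(g)+108z^3\mathcal S_1(zg)+81z^2\mathcal S_0(z^2g)\big]\Big).
\end{equation}
Since $z=2bs^\ell$, we have
\[
n^{-3/2}z^{2-m}g\sim\big(t_m,(2b)^{2-m}\varphi_0^{*3}\big).
\]
The series $z^2g$ is divisible by $s^n$. By \eqref{tail}, its part with indices above $2n$ is smaller than any power of $1/n$. Hence \eqref{mult} applies to all three terms. After multiplication by $f$ and by the remaining powers of $z$, each of them is concentrated at $t=\frac52$.

Now \eqref{pair} shows that \eqref{final} equals $(c_*+o(1))n^{-3/2}Q_k$, where
\[
c_*=\frac{(2b)^4}{36}\Big(\frac{36}{\alpha_2}+\frac{108}{\alpha_1}+\frac{81}{\alpha_0}\Big)\int_\R\varphi_0^{*5}(x)e^{-2x^2/15}\,dx .
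\]
The bracket is $25\big(\frac16+3-\frac9{16}\big)>0$, so $c_*>0$. The bound $B\ge e^{0.79n}$ follows from the asymptotics of $Q$ in Proposition~\ref{Prop:lin}. \qed

\end{document}
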